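\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsthm,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\q}[1]{\overline{#1}}
\newcommand{\nrm}{\trianglelefteq}
\newcommand{\Zen}[1]{\mathbf{Z}(#1)}
\newcommand{\Cen}[2]{\mathbf{C}_{#1}(#2)}
\newcommand{\gen}[1]{\langle #1\rangle}

\title[Groups with small conjugacy classes]{Groups with small conjugacy classes and Wiegold's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\footnotesize
\textsc{Abstract.} Let $G$ be a group whose conjugacy classes have size at most $n$. We prove that $|G'|\le n^{(1+\log_2 n)/2}$, as conjectured by Wiegold in 1957. If $G$ is finite, then only the classes outside one proper subgroup need to be bounded, and $2$ may be replaced by the smallest prime dividing $|G|$. These bounds are best possible. We also show that no fixed power of $n$ bounds the order of a perfect group with trivial center.
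\end{quote}

\section{Introduction}\label{sec:intro}

Let $G$ be a group in which every conjugacy class has size at most $n$. It was discovered by B.~H. Neumann \cite{N54} that the derived subgroup $G'$ is then finite. Wiegold \cite{W57} gave the first explicit bound for its order, and he conjectured that
\[
|G'|\le n^{(1+\log_2 n)/2}.
\]
See \cite{GM11,NV77} for accounts of this problem.

Vaughan-Lee proved the conjecture for nilpotent groups in \cite{V74}. P.~M. Neumann and Vaughan-Lee showed in \cite{NV77} that $|G'|\le n^{(5+\log_2 n)/2}$ if $G$ is solvable. For arbitrary groups, bounds of the form $n^{(c+\log_2 n)/2}$ were obtained from the Classification of Finite Simple Groups, with $c=41$ by Cartwright \cite{C84}, with $c=13$ by Segal and Shalev \cite{SS99}, and with $c=7$ by Guralnick and Mar\'oti \cite{GM11}. As far as we know, this last bound has not been improved, and the conjecture has remained open even for solvable groups. In another direction, Skutin proved in \cite{Sk19} that Vaughan-Lee's bound for a finite $p$-group persists when only the classes outside a proper subgroup are bounded.

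Our strategy has a parallel in Schroeder's study \cite{S24} of the invariant $d_{p'}(G)$, the number of $p$-regular classes of $G$ divided by $|G|_{p'}$. He obtains best possible bounds by applying the inequality $d_{p'}(G)\le d_{p'}(K)d_{p'}(G/K)$ along a normal series. Each layer then costs a definite factor, and the nonabelian simple groups can be examined on their own. We work with the corresponding inequality for a single class, Lemma \ref{lemma:1}(1). Removing a layer from the top of $G$ divides the bound on the class sizes by a definite factor, and we show that this pays for the part of $G'$ that is lost. The new bound is valid only on certain cosets, so the main task is to find a hypothesis on cosets that survives every step.

Our main result confirms Wiegold's conjecture.

\begin{theorem}\label{thm1}
Let $G$ be a group. If every conjugacy class of $G$ has size at most $n$, then $|G'|\le n^{(1+\log_2 n)/2}$.
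\end{theorem}

We deduce it from a stronger statement about finite groups.

\begin{theorem}\label{thm2}
Let $G$ be a nontrivial finite group, let $p$ be the smallest prime dividing $|G|$, and let $n\ge 1$.
\begin{enumerate}[nolistsep,label=\textup{(\arabic*)}]
\item Assume that $G$ has a proper subgroup $M$ such that $|x^G|\le n$ for all $x\in G-M$. Then $|G'|\le n^{(1+\log_p n)/2}$.
\item Assume that $|x^G|\le n$ for all $x\in G$. If $|G'|= n^{(1+\log_p n)/2}$, then $n$ is a power of $p$ and $G/\Zen{G}$ is a $p$-group.
\end{enumerate}
\end{theorem}

Part (1) says that if $|G'|>n^{(1+\log_p n)/2}$, then $G$ is generated by its classes of size greater than $n$. For $p$-groups this is Skutin's theorem, which answered Wiegold's Problem 4.69 in \cite{K}.

The bound is attained for every prime power $n=p^b$, as a well-known example shows. Let $P=\mathbb{F}_p^{b+1}\times\mathbb{F}_p^{b(b+1)/2}$ with the product
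\[
(u,s)(v,t)=\big(u+v,\ s+t+(u_iv_j)_{i<j}\big).
\]
Then every noncentral class of $P$ has size $p^b$, and $|P'|=p^{b(b+1)/2}$. Note that part (2) needs all classes to be bounded: equality holds in part (1) for $G=\mathrm{SL}_2(3)$, $M=Q_8$ and $n=4$.

Finally, let $G$ be a finite group with trivial center and largest class size $n$. Gorshkov recently proved in \cite{G26} that $|G|\le n^{64(\log n)^5}$. If $G$ is also perfect, it has been conjectured that $|G|\le n^2$; see \cite[Problem 20.30]{K} and \cite{G26}. In this case Theorem \ref{thm1} gives $|G|\le n^{(1+\log_2 n)/2}$. It turns out that this is the correct bound up to a constant factor in the exponent.

\begin{theorem}\label{thm3}
For infinitely many $n$, there is a finite perfect group $G$ with trivial center and largest class size $n$ such that $|G|>n^{(\log_2 n)/150}$. In particular, the inequality $|G|\le n^2$ can fail for such groups.
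\end{theorem}

In Section \ref{sec:properties} we collect the properties of class sizes that we need. Section \ref{sec:chief} treats noncentral chief factors. It contains our only use of the Classification, which is not needed for solvable groups. Theorem \ref{thm2}(1) and Theorem \ref{thm1} are proved in Section \ref{sec:bound}, and Theorem \ref{thm2}(2) and Theorem \ref{thm3} in Section \ref{sec:extremal}. Lemma \ref{lemma:2} and part (2) of the proof of Proposition \ref{prop:main} adapt the argument for $p$-groups in \cite{Sk19}, which in turn builds on \cite{V74}. The new ingredients are the cyclic quotient that carries the hypothesis across different primes, and the descent through a noncentral chief factor.

\section{Properties of class sizes}\label{sec:properties}

We fix a prime $p$ and write $\log$ for the logarithm to base $p$. Except in the proofs of Theorems \ref{thm1} and \ref{thm3}, $G$ denotes a finite group whose order has no prime divisor smaller than $p$. This is no restriction when $p=2$. Put $f(b)=b(b+1)/2$, so that $n^{(1+\log n)/2}=p^{f(b)}$ when $n=p^b$. We have
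\begin{equation}\label{eq:f}
f(b)=f(\gamma)+f(b-\gamma)+\gamma(b-\gamma),
\end{equation}
and in particular $f(b)=f(b-1)+b$.

\begin{lemma}\label{lemma:1}
Let $K\nrm G$ and $x\in G$.
\begin{enumerate}[nolistsep,label=\textup{(\arabic*)}]
\item We have $|x^G|\ge [K:\Cen{K}{x}]\cdot|(xK)^{G/K}|$.
\item If $Y\le X\le K$ are normal in $G$, then $[X/Y:\Cen{X/Y}{x}]\le[K:\Cen{K}{x}]$.
\item Assume $G=K\gen{x}$, and let $E=\{a\in K:[a,x]\in K'\}$. Then $|x^G|=[K:\Cen{K}{x}]$. Moreover, $E$ is a subgroup containing $K'$, and
\[
[G':K']=[K:E]=|(xK')^{G/K'}|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The class $x^G$ maps onto the class of $xK$ with fibers of equal size, and the fiber containing $x$ contains $x^K$. This proves (1). In (2), the left side is the number of $X$-conjugates of $xY$, which is at most $|x^K|$.

In (3), we have $x^G=x^K$. The map $a\mapsto[a,x]K'$ is a homomorphism from $K$ to $G'/K'$ with kernel $E$. Its image is normal in $G/K'$ with abelian quotient, so the map is onto. Finally, $E/K'$ is the centralizer of $x$ in $K/K'$.
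\end{proof}

Suppose $C\nrm G$ and $G/C$ is cyclic. We call $x\in G$ a \emph{$C$-generator} of $G$ if $G=C\gen{x}$. If $x$ is a $C$-generator, then so is every element of $Cx$. Hence the $C$-generators generate $G$.

Our induction will bound the class sizes of the $C$-generators that lie outside a further subgroup $D$. The next lemma allows us to absorb $D$ on passing to a subgroup of prime index.

\begin{lemma}\label{lemma:2}
Assume that $G/G'$ is not cyclic. Let $C\nrm G$ with $G/C$ cyclic, and let $D$ be either the empty set or a proper subgroup of $G$ containing $G'$. Then there are a normal subgroup $A$ of prime index in $G$ and a subgroup $B\nrm A$ with $A/B$ cyclic such that the following hold.
\begin{enumerate}[nolistsep,label=\textup{(\arabic*)}]
\item Every $B$-generator of $A$ is a $C$-generator of $G$ lying outside $D$.
\item There is a $C$-generator $x$ of $G$ outside $A$. Unless $D$ is a subgroup of index $2$, we can also choose $x$ outside $D$.
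\end{enumerate}
\end{lemma}

\begin{proof}
If $D$ is empty, put $C_0=C$. Otherwise, choose a subgroup $D_1\ge D$ of prime index $r$ in $G$ and put $C_0=C\cap D_1$.

Suppose first that $G/C_0$ is cyclic. Then every $C_0$-generator is a $C$-generator lying outside $D$. Since $G/G'$ is not cyclic, $G$ has two normal subgroups of the same prime index, and at most one of them contains $C_0$. Let $A$ be one that does not, and put $B=A\cap C_0$. Then $G=AC_0$ and $A/B\cong G/C_0$. So every $B$-generator $y$ of $A$ is a $C_0$-generator of $G$, which gives (1). For (2), take any $x\in C_0y-A$.

Now suppose that $G/C_0$ is not cyclic. Then $C\not\le D_1$ and $r$ divides $[G:C]$. Let $C_1$ be the unique subgroup of index $r$ in $G$ that contains $C$. As $G/(C_1\cap D_1)$ is elementary abelian of order $r^2$, there is a third subgroup $A$ of index $r$ containing $C_1\cap D_1$. We have $G=AC$, and we put $B=A\cap C$. A $B$-generator $y$ of $A$ is a $C$-generator of $G$, so $y\notin C_1$. Since $A\cap D_1=A\cap C_1$, it follows that $y\notin D$. This gives (1).

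For (2), note that the proportion of the coset $Cy$ lying in $A$ is $1/r$. If $Cy$ meets $D$, then $G=CD$ and the proportion lying in $D$ is $1/[G:D]$. The sum of these proportions is less than $1$ unless $[G:D]=2$.
\end{proof}

\section{Noncentral chief factors}\label{sec:chief}

Throughout this section, $L/K$ is a noncentral chief factor of $G$ such that $G/L$ is cyclic. We write $\q{G}=G/K$ and use bars for images in $\q{G}$. Our first goal is the following estimate.

\begin{proposition}\label{prop:chief}
There are $L$-generators $y$ and $z$ of $G$ with $G=K\gen{y,z}$ such that the numbers $\gamma=\log|\q{y}^{\q{G}}|$ and $\delta=\log|\q{z}^{\q{G}}|$ satisfy $\gamma>1$ and
\begin{equation}\label{eq:chief}
\log[G':[K,G]]+\gamma-\delta\le f(\gamma).
\end{equation}
If equality holds, then $\gamma$ is an integer and $G$ has a class of size greater than $p^\gamma$.
\end{proposition}

\begin{remark}\label{remark:1}
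To prove Proposition \ref{prop:chief}, we may factor out $[K,G]$ and so assume that $K\le\Zen{G}$. Then Lemma \ref{lemma:1}(3), applied to $L$ and any $L$-generator, shows that $[G':L']\le[L:L'K]$.
\end{remark}

We treat the two kinds of chief factor separately.

\begin{lemma}\label{lemma:abelian}
Proposition \ref{prop:chief} holds if $\q{L}$ is abelian.
\end{lemma}

\begin{proof}
Let $|\q{L}|=q^e$ with $q$ prime, and let $v_1,\dots,v_e\in L$ map to a basis of $\q{L}$. Let $y$ be any $L$-generator and put $z=v_1y$. Since $\q{y}$ acts irreducibly and nontrivially on $\q{L}$, we have $\q{G}=\gen{\q{y},\q{z}}$, and both $\q{y}$ and $\q{z}$ have trivial centralizer in $\q{L}$. Hence $\gamma=\delta=e\log q\ge e$. A chief factor of order $p$ is central because $|G|$ is coprime to $p-1$, so $\gamma>1$.

We assume that $K$ is central, as in Remark \ref{remark:1}. Then $L'$ is central, and it is generated by the commutators $[v_i,v_j]$ with $i<j$, each of order dividing $q$. Therefore,
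\[
\log|G'|\le \binom{e}{2}\log q+e\log q=\frac{\gamma(e+1)}{2}\le f(\gamma).
\]

Suppose that equality holds. Then $q=p$, $\gamma=e$, and these commutators are independent, so $|v_1^L|=p^{e-1}$. The size of the class of $\q{v}_1$ in $\q{G}$ is greater than $1$ and divides the order of an irreducible cyclic subgroup of $\mathrm{GL}_e(p)$. It is therefore coprime to $p$, and so it exceeds $p$. As $v_1^L\subseteq v_1K$, we obtain $|v_1^G|>p^{e-1}\cdot p=p^\gamma$.
\end{proof}

For nonabelian chief factors we need three known results. The first two depend on the Classification.
\begin{enumerate}[label=(\alph*)]
\item If $X$ is a noncyclic finite group with a unique minimal normal subgroup $N$, and $X/N$ is cyclic, then $X$ is generated by two elements. This is a special case of the main theorem of Lucchini and Menegazzo \cite{LM97}.
\item The Schur multiplier $M(S)$ of a nonabelian finite simple group $S$ satisfies $|M(S)|^2\le|S|$. Indeed, the list of multipliers in \cite{ATLAS} shows that $|M(S)|\le48$, except that $|M(S)|$ may be a larger divisor of $m$ when $S$ is $\mathrm{PSL}_m(q)$ or $\mathrm{PSU}_m(q)$. The simple groups of order less than $48^2$ are those in Table \ref{table:small} together with $\mathrm{PSL}_2(13)$, whose multiplier has order $2$.
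\item If a finite group $X$ is generated by two elements, then every generating pair of a quotient of $X$ lifts to a generating pair of $X$. This is Gasch\"utz's lemma \cite{G55}.
\end{enumerate}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{ccccc}
\hline
$S$ & $|S|$ & $|M(S)|$ & $2^\gamma\ge$ & $\gamma(\gamma-3)/2>$\\ \hline
$A_5$ & 60 & 2 & 12 & 1.04\\
$\mathrm{PSL}_2(7)$ & 168 & 2 & 13 & 1.29\\
$A_6$ & 360 & 6 & 19 & 2.64\\
$\mathrm{PSL}_2(8)$ & 504 & 1 & 23 & 3.44\\
$\mathrm{PSL}_2(11)$ & 660 & 2 & 26 & 3.99\\ \hline
\end{tabular}
\medskip
\caption{The nonabelian simple groups of order at most $2^{10}$.}\label{table:small}
\end{table}

\begin{lemma}\label{lemma:nonabelian}
Proposition \ref{prop:chief} holds, with strict inequality in \eqref{eq:chief}, if $\q{L}$ is nonabelian.
\end{lemma}

\begin{proof}
Here $p=2$ by the Feit--Thompson theorem, and $\q{L}\cong S^k$ for a nonabelian simple group $S$.

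(1) We choose $y$ and $z$. Let $Z=\Cen{\q{G}}{\q{L}}$. Since $\q{G}'=\q{L}$, we have $[Z,\q{G}]\le Z\cap\q{L}=1$, so $Z$ is central. The group $\q{G}/Z$ has the unique minimal normal subgroup $\q{L}Z/Z$, with cyclic quotient. Let $x$ be an $L$-generator. By (a) and (c), there are $y,z\in Lx$ with $\q{G}=\gen{\q{y},\q{z}}Z$. Then $\gen{\q{y},\q{z}}$ contains $\q{G}'=\q{L}$, and so it equals $\q{G}$. We label $y$ and $z$ so that $\gamma\ge\delta$.

(2) The centralizers of $\q{y}$ and $\q{z}$ in $\q{L}$ intersect trivially. By Lemma \ref{lemma:1}(3), this gives
\[
\log|\q{L}|\le\gamma+\delta\le2\gamma,
\]
and in particular $\gamma>1$. Now assume that $K$ is central. We have $L=L'K$, so $G'=L'$ by Remark \ref{remark:1}, and $L'$ is a perfect central extension of $S^k$. Hence $|G'|\le|\q{L}|\,|M(S)|^k$, and the left side of \eqref{eq:chief} is at most $2\gamma+k\log|M(S)|$. It therefore suffices to show that
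\begin{equation}\label{eq:mult}
k\log|M(S)|<\gamma(\gamma-3)/2.
\end{equation}

(3) Suppose $|\q{L}|>2^{10}$. Then $\gamma>5$, and (b) gives
\[
k\log|M(S)|\le\tfrac12\log|\q{L}|\le\gamma<\gamma(\gamma-3)/2.
\]

(4) In the remaining cases, $k=1$ and $S$ is listed in Table \ref{table:small}. For $S\ne A_5$, the lower bound for the integer $2^\gamma$ given there follows from $2^{2\gamma}\ge|S|$. If $S=A_5$, then $\q{G}/Z$ is $A_5$ or $S_5$, and $2^\gamma$ and $2^\delta$ are the class sizes of two elements generating this group. The only nontrivial class of size less than $12$ in either group consists of the transpositions of $S_5$, and two transpositions do not generate $S_5$. So $2^\gamma\ge12$. Since $\log 6<2.59$, the last column of the table proves \eqref{eq:mult}.
\end{proof}

Lemmas \ref{lemma:abelian} and \ref{lemma:nonabelian} together prove Proposition \ref{prop:chief}. We can now remove the layer $L/K$.

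\begin{proposition}\label{prop:descent}
Assume that $|g^G|\le p^b$ for every $L$-generator $g$ outside $K$. Then there are a subgroup $H$ with $K\le H<G$ and $H/K$ cyclic, and a number $\gamma$ with $1<\gamma\le b$, such that the following hold.
\begin{enumerate}[nolistsep,label=\textup{(\arabic*)}]
\item Every $K$-generator $h$ of $H$ satisfies $|h^H|\le p^{b-\gamma}$.
\item We have $\log[G':H']\le f(\gamma)+b-\gamma$. If equality holds, then $\gamma$ is an integer and $G$ has a class of size greater than $p^\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $y$, $z$, $\gamma$ and $\delta$ from Proposition \ref{prop:chief}, and let $H=K\gen{y}$. As $\q{G}=\gen{\q{y},\q{z}}$ is nonabelian, we have $H<G$ and $y,z\notin K$.

Let $h$ be a $K$-generator of $H$. Then $\gen{\q{h}}=\gen{\q{y}}$. So $h$ is an $L$-generator of $G$ outside $K$, and the class of $\q{h}$ in $\q{G}$ has size $p^\gamma$. Lemma \ref{lemma:1} gives $|h^H|=[K:\Cen{K}{h}]\le p^{b-\gamma}$. This proves (1) and shows that $\gamma\le b$.

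Let $W=K/K'$. Since $G=K\gen{y,z}$, we have
\[
[K,G]/K'=[W,y][W,z]\qquad\text{and}\qquad H'/K'=[W,y].
\]
By Lemma \ref{lemma:1}(2) and (1), it follows that
\[
[[K,G]:H']\le|[W,z]|=[W:\Cen{W}{z}]\le[K:\Cen{K}{z}]\le p^{b-\delta}.
\]
Combining this with \eqref{eq:chief} yields the inequality in (2). Equality in (2) forces equality in \eqref{eq:chief}, which gives the last assertion.
\end{proof}

\section{The bound for the derived subgroup}\label{sec:bound}

We now prove the statement that carries the induction. A subgroup $D$ of index $2$ needs an extra hypothesis because of the exception in Lemma \ref{lemma:2}(2). Of course, this can only occur when $p=2$.

\begin{proposition}\label{prop:main}
Let $C\nrm G$ with $G/C$ cyclic, and let $D$ be either the empty set or a proper subgroup of $G$ containing $G'$. Let $b\ge0$ be a real number, and assume that $|y^G|\le p^b$ for every $C$-generator $y$ outside $D$. If $D$ is a subgroup of index $2$, assume also that $|y^G|\le p^{b+1}$ for every $C$-generator $y$. Then
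\[
\log|G'|\le f(b)+\epsilon,
\]
where $\epsilon=1$ if $D$ is a subgroup of index $2$ and $b\ge1$, and $\epsilon=0$ otherwise. If equality holds, then $b$ is an integer.
\end{proposition}

\begin{proof}
We argue by induction on $|G|$. If $G$ is abelian, the inequality is clear and equality forces $b=0$. So let $G$ be nonabelian.

(1) Suppose $G/G'$ is cyclic.

Put $L=G'$ and choose a chief factor $L/K$ of $G$. It is not central, since otherwise $G/K$ would be abelian. Every $L$-generator is a $C$-generator lying outside $D$, so Proposition \ref{prop:descent} applies and gives $H$ and $\gamma$. We apply the inductive hypothesis to $H$, with $K$, $\emptyset$ and $b-\gamma$ in place of $C$, $D$ and $b$. This gives $\log|H'|\le f(b-\gamma)$. Using \eqref{eq:f} and $\gamma>1$, we obtain
\begin{equation}\label{eq:cyclic}
\log|G'|\le f(\gamma)+(b-\gamma)+f(b-\gamma)\le f(b).
\end{equation}
If equality holds throughout, then $b=\gamma$ and equality holds in Proposition \ref{prop:descent}(2). So $b$ is an integer.

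(2) Suppose $G/G'$ is not cyclic.

Take $A$, $B$ and $x$ from Lemma \ref{lemma:2}. Every $B$-generator $y$ of $A$ satisfies $|y^G|\le p^b$. If $b<1$, then all these elements are central in $G$. But then $A$ is central and $G$ is abelian, a contradiction. So $b\ge1$, and the choice of $x$ gives $|x^G|\le p^{b+\epsilon}$.

If $A'=G'$, we finish by applying the inductive hypothesis to $A$ with $B$, $\emptyset$ and $b$. So assume that $A'<G'$, and let $E=\{a\in A:[a,x]\in A'\}$. By Lemma \ref{lemma:1}(3), $E$ is a proper subgroup of $A$ containing $A'$, and
\[
[G':A']=[A:E]\le|x^G|\le p^{b+\epsilon}.
\]

Let $y\in A-E$. We claim that $\Cen{G}{y}\le A$. If not, then $G=A\Cen{G}{y}$, so $yA'$ is central in $G/A'$ and $y\in E$. Thus $|y^A|=|y^G|/[G:A]\le|y^G|/p$.

It follows that $|y^A|\le p^{b-1}$ for every $B$-generator $y$ of $A$ outside $E$, while $|y^A|\le p^b$ for every $B$-generator. Hence the inductive hypothesis applies to $A$ with $B$, $E$ and $b-1$. It gives
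\begin{equation}\label{eq:noncyclic}
\log|A'|\le f(b-1)+\epsilon',
\end{equation}
where $\epsilon'=1$ if $[A:E]=2$ and $b\ge2$, and $\epsilon'=0$ otherwise. If $\epsilon'=0$, then
\[
\log|G'|\le b+\epsilon+f(b-1)=f(b)+\epsilon.
\]
If $\epsilon'=1$, then $p=2$, $[G':A']=2$ and $b\ge2$, so
\[
\log|G'|\le 1+f(b-1)+1\le f(b).
\]
In either case, $\log|G'|=f(b)+\epsilon$ forces equality in \eqref{eq:noncyclic}, and then $b-1$ is an integer by induction.
\end{proof}

The first part of Theorem \ref{thm2} follows quickly.

\begin{proof}[Proof of Theorem \ref{thm2}(1)]
Write $n=p^b$. Every element outside the normal core of $M$ has a conjugate outside $M$. So if $K$ is a maximal normal subgroup of $G$ containing this core, then $|x^G|\le p^b$ for all $x\in G-K$.

If $G/K$ has prime order, we apply Proposition \ref{prop:main} with $C=K$ and $D=\emptyset$. Otherwise, $G/K$ is nonabelian simple and we apply Proposition \ref{prop:descent} with $L=G$. The resulting subgroup $H$ satisfies $\log|H'|\le f(b-\gamma)$ by Proposition \ref{prop:main}. So \eqref{eq:cyclic} holds again, and $|G'|\le p^{f(b)}$.
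\end{proof}

The passage to infinite groups is standard.

\begin{proof}[Proof of Theorem \ref{thm1}]
By \cite{N54}, $G'$ is finite, so $G'=H'$ for some finitely generated subgroup $H$. The center of $H$ is the intersection of the centralizers of finitely many generators, so it has finite index and is finitely generated. Let $Y$ be a torsion-free subgroup of finite index in $\Zen{H}$. Then $Y\cap H'=1$. Hence $H/Y$ is a finite group whose derived subgroup is isomorphic to $G'$ and whose classes have size at most $n$. Now apply Proposition \ref{prop:main} to $H/Y$ with $p=2$, $C=H/Y$ and $D=\emptyset$.
\end{proof}

\section{Groups with a large derived subgroup}\label{sec:extremal}

We first consider the groups that attain the bound.

\begin{proof}[Proof of Theorem \ref{thm2}(2)]
Write $n=p^b$. By Proposition \ref{prop:main} with $C=G$ and $D=\emptyset$, the number $b$ is an integer. So $G'$ is a $p$-group, and it suffices to prove that $G$ is nilpotent. Suppose not. Keeping $p$ and $b$ fixed, we take $G$ of least order among the nonnilpotent groups that have classes of size at most $p^b$ and satisfy $|G'|=p^{f(b)}$.

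If $G/G'$ is cyclic, then equality holds throughout \eqref{eq:cyclic}. So $b=\gamma$, and Proposition \ref{prop:descent}(2) provides a class of size greater than $p^b$, a contradiction. Hence $G/G'$ is not cyclic.

Since $G$ is not nilpotent, it has a noncentral chief factor $V=X/Y$ with $X\le G'$. This is a $p$-group of order at least $p^2$. Let $C=\Cen{G}{V}$. The normal $p$-subgroup $G'$ lies in $C$, so $G/C$ is abelian and irreducible on $V$, and is therefore cyclic. Every $C$-generator acts on $V$ without nontrivial fixed points.

Take $A$, $B$ and $x$ from Lemma \ref{lemma:2} with $D=\emptyset$. The subgroup $A$ contains $X$ and a $C$-generator of $G$. So $A$ is not nilpotent, and $A'$ covers $V$; that is, $(A'\cap X)/(A'\cap Y)\cong V$. By the minimality of $|G|$, we have $A'<G'$. All three parts of Lemma \ref{lemma:1} now give
\[
p^b\ge|x^G|\ge[A':\Cen{A'}{x}]\,[G':A']\ge|V|\,[G':A']\ge p^2\,[G':A'].
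\]
Together with \eqref{eq:noncyclic}, this yields
\[
\log|G'|\le(b-2)+f(b-1)+1=f(b)-1,
\]
which is a contradiction.
\end{proof}

We end with the perfect groups promised in the introduction. We start from a perfect group with a very large center, and then remove the center by means of a small faithful module.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $m\ge1$, and let $H\le\mathrm{GL}_{2m+2}(5)$ be the group of all block matrices
\[
\begin{pmatrix} I_m & X & T\\ 0 & s & Y\\ 0&0&I_m\end{pmatrix}
\qquad\text{with } s\in\mathrm{SL}_2(5).
\]
The matrices with $s=I_2$, $X=0$ and $Y=0$ form a central subgroup $Z$ of order $5^{m^2}$, and $[H:Z]=120\cdot5^{4m}$. The quotient $H/Z$ is perfect, because $\mathrm{SL}_2(5)$ is perfect and $s=-I_2$ inverts the pairs $(X,Y)$. Commutators of elements with $s=I_2$ give all elements of $Z$ with $T=XY$, and these generate $Z$. So $H$ is perfect.

The perfect group $L=H\times\mathrm{SL}_2(5)$ acts on $V=\mathbb{F}_5^{2m+2}\otimes\mathbb{F}_5^2$. The action is faithful since $H$ contains no nontrivial scalar matrix. Let $G=V\rtimes L$. The element $t=(1,-I_2)$ inverts $V$, so $V\le G'$ and $G$ is perfect. Also, $\Zen{G}\le\Cen{G}{V}=V$ and $\Cen{V}{t}=1$, so $\Zen{G}=1$.

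Let $n$ be the largest class size of $G$. Then $n\ge|t^G|=|V|$, so $n$ tends to infinity with $m$. A class of $G$ lies in the preimage of a class of $L$, and $Z$ is central in $L$. Therefore,
\[
n\le|V|\,[L:Z]=120^2\cdot5^{8m+4}<5^{8m+10}.
\]
On the other hand, $|G|=120^2\cdot5^{m^2+8m+4}>5^{m^2+8m+9}$. Hence
\[
\log_5|G|>\frac{(8m+10)^2}{64}>\frac{(\log_5n)^2}{64}.
\]
Since $64\log_25<150$, we conclude that $|G|>n^{(\log_2n)/150}$. The same estimates show that $|G|>n^2$ for all $m\ge10$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{C84} M. Cartwright, The order of the derived group of a BFC-group, J. London Math. Soc. (2) {\bf 30} (1984), 227--243.

\bibitem{ATLAS} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker and R.~A. Wilson, {\it Atlas of finite groups}, Oxford University Press, Eynsham, 1985.

\bibitem{G55} W. Gasch\"utz, Zu einem von B.~H. und H. Neumann gestellten Problem, Math. Nachr. {\bf 14} (1955), 249--252.

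\bibitem{G26} I. Gorshkov, On the order of a finite group with trivial centre and bounded conjugacy classes, arXiv:2609.31387.

\bibitem{GM11} R.~M. Guralnick and A. Mar\'oti, Average dimension of fixed point spaces with applications, Adv. Math. {\bf 226} (2011), 298--308.

\bibitem{K} E.~I. Khukhro and V.~D. Mazurov (eds.), {\it Unsolved problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{LM97} A. Lucchini and F. Menegazzo, Generators for finite groups with a unique minimal normal subgroup, Rend. Sem. Mat. Univ. Padova {\bf 98} (1997), 173--191.

\bibitem{N54} B.~H. Neumann, Groups covered by permutable subsets, J. London Math. Soc. {\bf 29} (1954), 236--248.

\bibitem{NV77} P.~M. Neumann and M.~R. Vaughan-Lee, An essay on BFC groups, Proc. London Math. Soc. (3) {\bf 35} (1977), 213--237.

\bibitem{S24} C.~A. Schroeder, Finite groups with many $p$-regular conjugacy classes, J. Algebra {\bf 641} (2024), 716--734.

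\bibitem{SS99} D. Segal and A. Shalev, On groups with bounded conjugacy classes, Quart. J. Math. Oxford Ser. (2) {\bf 50} (1999), 505--516.

\bibitem{Sk19} A. Skutin, Proof of a conjecture of Wiegold, J. Algebra {\bf 526} (2019), 1--5.

\bibitem{V74} M.~R. Vaughan-Lee, Breadth and commutator subgroups of $p$-groups, J. Algebra {\bf 32} (1974), 278--285.

\bibitem{W57} J. Wiegold, Groups with boundedly finite classes of conjugate elements, Proc. Roy. Soc. London Ser. A {\bf 238} (1957), 389--401.

\end{thebibliography}
\end{document}
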